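\documentclass[a4paper,12pt]{article}

\usepackage[utf8]{inputenc}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{enumerate}

\newtheorem{theo}{Theorem}
\newtheorem{conj}{Conjecture}
\newtheorem{prop}{Proposition}
\newtheorem{coro}{Corollary}

\def\cP{{\mathcal P}}

\title{A linear bound for $k$-connected orientations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
  We prove that every $2k$-connected simple graph of minimum degree at least
  $4k-2$ has a $k$-vertex-connected orientation, and that one can be found in
  polynomial time. In particular, vertex-connectivity $4k-2$ guarantees such an
  orientation. The previous bounds were quadratic in $k$, and Jackson and
  Thomassen conjectured that $2k$ is enough. We also prove that every
  $2k$-element-connected graph has a $k$-element-connected orientation.
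\end{abstract}

\section*{Introduction}

A digraph is \emph{$k$-connected} if it has more than $k$ vertices and stays
strongly connected whenever fewer than $k$ vertices are removed. We ask how well
connected a graph must be for its edges to be directed so as to form a
$k$-connected digraph. For arc-connectivity the answer is classical:
$2k$-edge-connectivity is necessary and sufficient, by Robbins \cite{Robbins}
for $k=1$ and by Nash-Williams \cite{NashWilliams} in general.

Let $f(k)$ be the least integer such that all $f(k)$-connected graphs have a
$k$-connected orientation. Thomassen \cite{Thomassen1989} conjectured that
$f(k)$ exists and, together with Jackson, proposed its value.
\begin{conj}[Jackson and Thomassen \cite{Thomassen1989}]\label{JT}
  For every positive integer $k$, $f(k)=2k$.
\end{conj}
Frank \cite{Frank} went further. Call a graph on more than $k$ vertices
\emph{weakly $2k$-connected} if it cannot be disconnected by removing $s$
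vertices and $t$ edges with $2s+t<2k$. This is necessary for having a
$k$-connected orientation, and Frank conjectured that it is sufficient.
Thomassen \cite{Thomassen2015} confirmed the case $k=2$, so $f(2)=4$; earlier,
Jord\'an \cite{Jordan} had shown $f(2)\le 18$. For every $k\ge 3$, Durand de
Gevigney \cite{DdG} refuted Frank's conjecture and showed that it is NP-complete
to recognize the graphs with a $k$-connected orientation.

The existence of $f(k)$ for all $k$ was established by Garamv\"olgyi, Jord\'an,
Kir\'aly and Vill\'anyi \cite{GJKV}, with $f(k)\le 320k^2$. The best bounds that
we know of are due to Bai, Bang-Jensen and Yan \cite{BBY}: $f(k)\le
(25k^2+41k-16)/2$ for $k\ge 3$, and $f(k)\le (8+o(1))k^2$. As a step towards
Conjecture \ref{JT}, the following was proposed, in the language of symmetric
digraphs.
\begin{conj}[Zhou, Bang-Jensen and Yan \cite{ZBY}]\label{ZBYC}
  For every $k$ there is an integer $z(k)$ such that every $2k$-connected simple
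  graph of minimum degree at least $z(k)$ has a $k$-connected orientation.
\end{conj}

Our main result, Theorem \ref{main}, proves Conjecture \ref{ZBYC} with
$z(k)=4k-2$. It follows that
\[
  2k\le f(k)\le 4k-2 .
\]
It also follows that, for simple graphs, Frank's condition is correct up to a
factor of two, and that the best connectivity of an orientation can be
approximated within this factor in polynomial time. The connectivity $2k$ in
Theorem \ref{main} cannot be lowered, however large the degrees are. We do not
settle Conjecture \ref{JT} itself, which amounts to replacing the degree bound
$4k-2$ by $2k$.

The proof has two ingredients. The first is the analogue of Nash-Williams'
theorem for element-connectivity (Theorem \ref{element}). Kir\'aly and Lau
\cite{KiralyLau} proved the rooted version, in which dipaths are required only
from one fixed terminal; see \cite{CheriyanZou} for the general problem and some
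special cases. We remove terminals one by one using the reduction of Hind and
Oellermann \cite{HindOellermann}, following the approach to splitting-off in
hypergraphs of \cite{BCKK,CCK}. We control the orientation by pairing the edges
at each vertex, a device used in \cite{KiralySzigeti} for Eulerian graphs.

The second ingredient is to direct edges by the signs of a linear dependency in
Kalai's hyperconnectivity matrix \cite{Kalai}, taken on the moment curve (a
setting studied in \cite{CrespoSantos}). The argument rests on the squared
polynomials that show that cyclic polytopes are neighborly \cite{Gale}. Rigidity
matroids were brought to the orientation problem in \cite{Jordan,GJKV}, and we
borrow from \cite{GJKV} the comparison of indegrees with a rank bound. Those
papers need rigid spanning subgraphs, and this forces quadratic connectivity. We
need only local dependencies, and a linear degree bound provides them.

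Section \ref{pre} collects the definitions and two preparatory facts. Sections
\ref{elt} and \ref{str} develop the two ingredients, independently of each
other. Section \ref{vtx} combines them and derives the consequences.

\section{Preliminaries}\label{pre}

Throughout, $k$ is a positive integer. Graphs are finite and loopless, and may
have parallel edges unless they are called simple. In a graph $G=(V,E)$ we write
$d_G(v)$ for the degree of $v$, $N_G(v)$ for its set of neighbors, and $N_G(A)$
for the set of vertices outside $A$ with a neighbor in $A$.

A \emph{separation} is a partition $(X,S,Y)$ of $V$ in which $X$ and $Y$ are
non-empty, and its \emph{order} is $|S|$. Edges between $X$ and $Y$ are allowed.
A digraph on more than $k$ vertices is $k$-connected if and only if every
separation $(X,S,Y)$ of order less than $k$ has an arc from $Y$ to $X$.

A \emph{pairing} of $G$ specifies, at each vertex $v$, a set of disjoint pairs
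of edges incident to $v$. It is \emph{maximal} if at each vertex at most one
edge is unpaired. Every pairing extends to a maximal one. An orientation is
\emph{compatible} with a pairing if, for every $v$, each pair at $v$ consists of
an arc entering $v$ and an arc leaving $v$. An orientation is \emph{smooth} if
the indegree and the outdegree of each vertex differ by at most one.

\begin{prop}\label{smooth}
  Every pairing has a compatible smooth orientation.
\end{prop}
\begin{proof}
  Extend the pairing to a maximal one. An edge has at most one partner at each
  of its ends, so the pairs link the edges into edge-disjoint open or closed
  trails. Orient each trail in one of its two directions.
\end{proof}

Let $T\subseteq V$ be a set of \emph{terminals}. An \emph{element} is an edge
(or arc) or a non-terminal vertex. We say that $T$ is
\emph{$\ell$-element-connected} in a graph (respectively, a digraph) if, after
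the removal of any fewer than $\ell$ elements, there is still a path
(respectively, a dipath) from every terminal to every other. By Menger's theorem
\cite{Menger}, this means that from every terminal to every other there are
$\ell$ paths (respectively, dipaths) no two of which share an element. We use
the following known result; see also \cite{ChekuriKorula}.

\begin{theo}[Hind and Oellermann \cite{HindOellermann}]\label{HO}
  Let $T$ be $\ell$-element-connected in a graph $G$ and let $e$ be an edge with
  both ends outside $T$. Then $T$ is $\ell$-element-connected in $G-e$ or in
  $G/e$.
\end{theo}

Loops created by a contraction are discarded. We need the theorem in the
following form.

\begin{prop}\label{forest}
  If $T$ is $\ell$-element-connected in $G$, then $T$ is
  $\ell$-element-connected in a subgraph $W$ of $G$ such that
  \begin{enumerate}[(a)]
    \item $W-T$ is a forest,
    \item each component of $W-T$ is joined to each terminal by at most one edge
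      of $W$,
    \item each non-terminal vertex of $W$ has degree at least $2$ in $W$.
  \end{enumerate}
\end{prop}
\begin{proof}
  Apply Theorem \ref{HO} until no two non-terminals are adjacent. Then keep only
  one edge from each class of parallel edges between a terminal and a
  non-terminal. This preserves the $\ell$-element-connectivity, since a
  non-terminal lies on at most one of $\ell$ element-disjoint paths. Call the
  resulting graph $H$.

  Each non-terminal of $H$ arises by contracting a tree of $G-T$, possibly a
  single vertex, and these trees are disjoint. Let $W$ consist of $T$, these
  trees and the edges of $H$. Element-disjoint paths of $H$ lift to
  element-disjoint paths of $W$, and (a) and (b) hold. To obtain (c), repeatedly
  delete non-terminals of degree at most $1$; they lie on no path between
  terminals.
\end{proof}

\section{Element-connected orientations}\label{elt}

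The goal of this section is the following theorem.
\begin{theo}\label{element}
  If $T$ is $2k$-element-connected in a graph $G$, then $G$ has a smooth
  orientation in which $T$ is $k$-element-connected.
\end{theo}

By Proposition \ref{smooth} it suffices to prove the next statement, which is
better suited to induction.

\begin{prop}\label{pairing}
  If $T$ is $2k$-element-connected in $G$, then $G$ has a pairing such that $T$
  is $k$-element-connected in every compatible orientation.
\end{prop}
\begin{proof}
  We use induction on $|T|$. For $|T|\le 1$ the empty pairing will do, so let
  $|T|\ge 2$. Let $W$ be given by Proposition \ref{forest} for $\ell=2k$. A
  pairing of $W$ is also a pairing of $G$, so it is enough to treat $W$.

  Choose $z\in T$ and put $T'=T\setminus\{z\}$. Build a graph $G'$ from $W$ by
  replacing $z$ with a complete graph $C$ that has one vertex $c_e$ for each
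  edge $e$ at $z$; the edge $e$ now ends at $c_e$ instead of $z$. A path of $W$
  that passes through $z$ along edges $e$ and $e'$ can be rerouted through the
  edge $c_ec_{e'}$. Element-disjoint paths remain element-disjoint under this
  change, so $T'$ is $2k$-element-connected in $G'$. Let $\cP'$ be the pairing
  of $G'$ given by induction.

  We define a pairing $\cP$ of $W$. At the vertices other than $z$, take the
  pairs of $\cP'$. The pairs of $\cP'$ at the vertices of $C$ link the edges
  that have an end in $C$ into trails, which we call the \emph{$C$-trails}. An
  edge of $W$ can occur in a $C$-trail only as its first or last edge. Whenever
  a $C$-trail contains two edges of $W$, pair these two edges at $z$. Finally,
  extend the result to a maximal pairing $\cP$ of $W$.

  Let $D$ be an orientation of $W$ compatible with $\cP$, and let $\Phi$ be a
  set of fewer than $k$ elements of $D$ with respect to $T$. We show that all
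  terminals lie in one strong component of $D-\Phi$.

  By the choice of the pairs at $z$, each $C$-trail can be oriented as a
  directed trail that agrees with $D$ on the edges of $W$. This extends $D$ to
  an orientation $D'$ of $G'$ compatible with $\cP'$. Hence $D'-\Phi$ contains a
  dipath from any vertex of $T'$ to any other. Contracting $C$ back to $z$, we
  see that the same holds in $D-\Phi$.

  It remains to connect $z$ to $T'$ in both directions. Since $d_W(z)\ge 2k$ and
  $\cP$ is maximal, at least $k$ arcs of $D$ leave $z$. By (c) and the
  maximality of $\cP$, some arc leaves each non-terminal. Start with an arc
  leaving $z$ and keep following arcs until a terminal is reached. If the first
  arc does not end at a terminal, it enters a component $K$ of $W-T$. As $K$ is
  a tree, the walk repeats no vertex of $K$, so it does reach a terminal. This
  terminal is not $z$, because by (b) the first arc is the only edge between $z$
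  and $K$. Again by (b), different first arcs never enter the same component of
  $W-T$. We thus obtain $k$ element-disjoint dipaths from $z$ to $T'$, and one
  of them avoids $\Phi$. The same argument, following arcs backwards, gives a
  dipath from $T'$ to $z$ in $D-\Phi$.
\end{proof}

\section{Stresses}\label{str}

In this section $G=(V,E)$ is a simple graph with $V=\{1,\dots,n\}$, so that real
polynomials can be evaluated at vertices. A \emph{stress} of $G$ is a function
$\omega:V\times V\to\mathbb R$ such that $\omega(u,v)=-\omega(v,u)$ for all
$u,v$, $\omega(u,v)=0$ whenever $uv\notin E$, and
\begin{equation}\label{eq}
  \sum_{v\in V}\omega(u,v)\,p(v)=0
\end{equation}
for every $u\in V$ and every polynomial $p$ of degree at most $2k-2$. The
stresses form a vector space; for $k=1$ they are the circulations. The
\emph{support} of $\omega$ is the subgraph formed by the edges $uv$ with
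$\omega(u,v)\ne 0$ and their ends.

Our first fact is the usual rank bound for the hyperconnectivity matrix
\cite{Kalai}.

\begin{prop}\label{count}
  Let $U\subseteq V$ with $|U|\ge 2k-1$. If $G[U]$ has more than $(2k-1)(|U|-k)$
  edges, then $G$ has a non-zero stress whose support is contained in $G[U]$.
\end{prop}
\begin{proof}
  Put $r=2k-1$ and let $P$ be the $|U|\times r$ matrix with entries $u^j$, for
  $u\in U$ and $0\le j<r$. It has rank $r$, so $M\mapsto P^{\sf T}M$ maps the
  $|U|\times r$ matrices onto the $r\times r$ matrices. Hence the matrices $M$
  for which $P^{\sf T}M$ is skew-symmetric form a space of dimension
  \[
    r|U|-\binom{r+1}{2}=(2k-1)(|U|-k).
  \]
  Consider the skew-symmetric $U\times U$ matrices $\Omega$ that vanish on
  non-adjacent pairs. They form a space whose dimension is the number of edges
  of $G[U]$, and $\Omega\mapsto\Omega P$ maps it into the former space. So
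  $\Omega P=0$ for some $\Omega\neq 0$. Extended by zeros, $\Omega$ is the
  required stress.
\end{proof}

For the rest of the section we fix a stress $\omega$ with support $B$. The
\emph{sign orientation} of $B$ directs $uv$ from $u$ to $v$ when
$\omega(u,v)>0$. A separation $(X,S,Y)$ of $V$ is \emph{open} if its order is
less than $k$ and no edge of $B$ joins $X$ and $Y$. The sign orientation takes
care of all the separations of order less than $k$ that are not open.

\begin{prop}\label{sign}
  Let $(X,S,Y)$ be a separation of order less than $k$ that is not open. Then
  the sign orientation of $B$ has an arc from $X$ to $Y$ and an arc from $Y$ to
  $X$.
\end{prop}
\begin{proof}
  The polynomial $p(t)=\prod_{s\in S}(t-s)^2$ has degree at most $2k-2$,
  vanishes on $S$ and is positive on $X\cup Y$. By \eqref{eq},
  \[
    0=\sum_{x\in X}p(x)\sum_{v\in V}\omega(x,v)p(v)
     =\sum_{x\in X}\sum_{y\in Y}\omega(x,y)p(x)p(y),
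  \]
  because the terms with $v\in S$ vanish and those with $v\in X$ cancel in
  pairs. The last sum has a non-zero term, so it has terms of both signs.
\end{proof}

We now study the open separations.

\begin{prop}\label{degree}
  \begin{enumerate}[(a)]
    \item Every vertex of $B$ has at least $2k$ neighbors in $B$.
    \item Let $(X,S,Y)$ be an open separation and let $w\in S$ be a vertex of
      $B$. If $N_B(w)\cap X\ne\emptyset$, then $|N_B(w)\cap X|>k$.
  \end{enumerate}
\end{prop}
\begin{proof}
  (a) Suppose that $1\le |N_B(u)|\le 2k-1$. Let $p$ have as its roots, all
  simple, the vertices of $N_B(u)$ except one. Then \eqref{eq} has exactly one
  non-zero term, which is impossible.

  (b) Suppose that $Q=N_B(w)\cap X$ satisfies $1\le |Q|\le k$, and choose
  $x_0\in Q$. The polynomials
  \[
    p(t)=\prod_{s\in S\cup (Q\setminus\{x_0\})}(t-s)
    \qquad\text{and}\qquad
    q(t)=\prod_{s\in S\setminus\{w\}}(t-s)
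  \]
  have degree at most $2k-2$. Using \eqref{eq} and the fact that $\omega$
  vanishes on $X\times Y$, we get
  \begin{align*}
    0&=\sum_{x\in X}\sum_{v\in V}\omega(x,v)\bigl(p(x)q(v)+q(x)p(v)\bigr)\\
     &=\sum_{x\in X}\sum_{v\in X}\omega(x,v)\bigl(p(x)q(v)+q(x)p(v)\bigr)
       +q(w)\sum_{x\in X}\omega(x,w)p(x).
  \end{align*}
  The double sum in the last line is zero by skew-symmetry. The remaining term
  equals $q(w)\,\omega(x_0,w)\,p(x_0)\ne 0$, a contradiction.
\end{proof}

Call a vertex $a$ of $B$ \emph{central} if there is no open separation $(X,S,Y)$
such that $N_B(a)$ meets both $X$ and $Y$. We find central vertices by taking a
minimal set with few neighbors, as is commonly done to find highly connected
sets of vertices (see, for example, \cite{CDHH}).

\begin{prop}\label{central}
  Let $(X_0,S_0,Y_0)$ be an open separation. If $X_0$ contains a vertex of $B$,
  then it contains a central vertex.
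\end{prop}
\begin{proof}
  We have $N_B(X_0\cap V(B))\subseteq S_0$ and $|S_0|\le k-1\le 2k-2$. So we can
  choose an inclusionwise minimal non-empty set $A\subseteq X_0\cap V(B)$ with
  $|N_B(A)|\le 2k-2$. We claim that every $a\in A$ is central.

  Otherwise $N_B(a)$ meets both $X$ and $Y$ for some open separation $(X,S,Y)$,
  and this forces $a\in S$. Exchanging $X$ and $Y$ if necessary, we may assume
  that $|N_B(A)\cap X|\le k-1$. By Proposition \ref{degree}(b), $N_B(a)$ has
  more than $k$ vertices in $X$. They all lie in $A\cup N_B(A)$, so $A\cap
  X\ne\emptyset$. Moreover $A\cap X\neq A$, since $a\in S$. As the separation is
  open,
  \[
    N_B(A\cap X)\subseteq (N_B(A)\cap X)\cup S,
  \]
  and the right-hand side has at most $2k-2$ vertices. This contradicts the
  minimality of $A$.
\end{proof}

\section{Vertex-connected orientations}\label{vtx}

We are ready for the main result.
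\begin{theo}\label{main}
  Every $2k$-connected simple graph of minimum degree at least $4k-2$ has a
  $k$-connected orientation. Such an orientation can be found in polynomial
  time, even when $k$ is part of the input.
\end{theo}

\begin{proof}
  Let $G=(V,E)$ be such a graph, with $V=\{1,\dots,n\}$; note that $n>2k$.
  Taking a generic linear combination of a basis of the stresses, we obtain a
  stress $\omega$ whose support $B$ contains the support of every stress of $G$.
  Open separations and central vertices refer to this $\omega$.

  Construct $G^+$ from $G$ by adding, for each central vertex $a$, a new vertex
  $a'$ joined to all the vertices of $N_B(a)$. Let $T$ be the set of new
  vertices. By Proposition \ref{degree}(a), each set $N_B(a)$ has at least $2k$
  vertices. Since $G$ is $2k$-connected, Menger's theorem gives $2k$ disjoint
  paths in $G$, possibly trivial, between any two of these sets. Hence $T$ is
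  $2k$-element-connected in $G^+$. By Theorem \ref{element}, $G^+$ has a smooth
  orientation $D^+$ in which $T$ is $k$-element-connected.

  Let $D$ be the orientation of $G$ that follows the sign orientation on $B$ and
  agrees with $D^+$ on all other edges. We claim that $D$ is $k$-connected. If
  not, there is a separation $(X,S,Y)$ of $V$ of order less than $k$ such that
  $D$ has no arc from $Y$ to $X$. By Proposition \ref{sign}, this separation is
  open. So $D$ and $D^+$ agree on the edges between $X$ and $Y$, and
  \begin{equation}\label{noarc}
    D^+\text{ has no arc from $Y$ to $X$.}
  \end{equation}

  We first show that $X$ contains a vertex of $B$. Suppose that it does not.
  Then no vertex of $X$ is adjacent to $T$. Since $D^+$ is smooth, each vertex
  of $X$ is entered by at least $2k-1$ arcs of $D^+$, and by \eqref{noarc} these
  arcs all come from $U=X\cup S$. Therefore $|U|\ge 2k$, as $G$ is simple, and
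  the number of edges of $G[U]$ is at least
  \[
    (2k-1)|X|=(2k-1)(|U|-|S|)>(2k-1)(|U|-k).
  \]
  By Proposition \ref{count}, some non-zero stress has its support in $G[U]$. By
  Proposition \ref{degree}(a) applied to that stress, its support has more than
  $2k$ vertices, and so it meets $X$. But this support is contained in $B$, a
  contradiction. Counting leaving arcs instead, we see in the same way that $Y$
  contains a vertex of $B$.

  Proposition \ref{central} now gives central vertices $a\in X$ and $b\in Y$.
  Extend $(X,S,Y)$ to a separation $(X^+,S,Y^+)$ of $V\cup T$ as follows: for
  each central vertex $c$, put $c'$ in $X^+$ if $N_B(c)$ meets $X$, and in $Y^+$
  otherwise. By the definition of central vertices, no edge incident to $T$
  joins $X^+$ and $Y^+$. Together with \eqref{noarc}, this shows that $D^+$ has
  no arc from $Y^+$ to $X^+$.

  The set $N_B(a)$ is contained in $X\cup S$ and is larger than $S$, so $a'\in
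  X^+$. The set $N_B(b)$ is contained in $Y\cup S$, so $b'\in Y^+$. Thus $D^+-S$
  has no dipath from $b'$ to $a'$, although $S$ consists of fewer than $k$
  non-terminals. This contradicts the choice of $D^+$, and proves that $D$ is
  $k$-connected.

  It remains to check the running time. The stresses are the solutions of a
  linear system with integer coefficients of absolute value at most $n^{2k-2}$,
  so a basis $\omega_1,\dots,\omega_m$ can be computed in polynomial time. The
  combination $\sum_i\lambda^i\omega_i$ can serve as $\omega$ for all but at
  most $m|E|$ values of $\lambda$, so it suffices to try
  $\lambda=1,\dots,m|E|+1$. A vertex $a$ of $B$ is central if and only if no two
  vertices of $N_B(a)$ can be separated in $B$ by removing fewer than $k$ other
  vertices. This is tested by maximum flow computations, and so is the
  alternative in Theorem \ref{HO}. Finally, the recursion in Proposition
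  \ref{pairing} has depth at most $|T|\le n$. It never increases the degree of a
  remaining terminal, so each step adds a complete graph on at most $n$
  vertices.
\end{proof}

The connectivity assumption is best possible. Two large complete graphs joined
by a matching of $2k-1$ edges form a $(2k-1)$-connected graph of large minimum
degree. In any orientation, one of the two complete graphs is entered by fewer
than $k$ arcs, so the orientation is not $k$-connected.

Theorem \ref{main} has the following consequences for the problems of Thomassen
and Frank, and for the problem shown to be NP-complete in \cite{DdG}.

\begin{coro}\label{cor}
  \begin{enumerate}[(a)]
    \item Every $(4k-2)$-connected graph has a $k$-connected orientation.
    \item Every weakly $4k$-connected simple graph has a $k$-connected
      orientation.
    \item There is a polynomial-time algorithm that, given a graph $G$ having a
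      $j$-connected orientation, returns a $\lfloor (j+2)/4\rfloor$-connected
      orientation of $G$. If $G$ is simple, the returned orientation is
      $\lfloor j/2\rfloor$-connected.
  \end{enumerate}
\end{coro}
\begin{proof}
  For (a), apply Theorem \ref{main} to the underlying simple graph and orient
  the other edges arbitrarily. For (b), a weakly $4k$-connected graph is
  $2k$-connected and has minimum degree at least $4k$. For (c), run the
  algorithm of Theorem \ref{main} on the underlying simple graph, with the
  largest $k$ for which its hypotheses hold. (If there is no such $k$, both
  claims are vacuous and any orientation will do.) A graph with a $j$-connected
  orientation is $j$-connected and has minimum degree at least $2j$. So $k\ge
  \lfloor (j+2)/4\rfloor$, and $k\ge\lfloor j/2\rfloor$ if $G$ is simple.
\end{proof}

The proof of Theorem \ref{main} uses the degree bound only at vertices outside
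$B$. A clique on $2k+1$ vertices has $(2k-1)(k+1)+1$ edges, so by Propositions
\ref{count} and \ref{degree}(a) all its vertices belong to $B$. Hence the degree
bound may be dropped at every vertex that lies in such a clique. In a
$2k$-connected chordal graph every maximal clique has at least $2k+1$ vertices,
so Conjecture \ref{JT} holds for chordal graphs.

We close by indicating why the method stops at $4k-2$. Let $B$ be any simple
graph, without isolated vertices, that has an orientation with the property in
Proposition \ref{sign}. Then $B$ has minimum degree at least $2k$. Indeed, a
vertex $v$ of smaller degree has, up to reversing all arcs, fewer than $k$
in-neighbors and at least one out-neighbor. The property then fails when
$X=\{v\}$ and $S$ is the set of in-neighbors of $v$. Now the $(2k-1)$-th power
of a path on $n\ge 2k$ vertices has exactly $(2k-1)(n-k)$ edges, and it has no
subgraph of minimum degree at least $2k$. So the edge count in Proposition
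\ref{count} is the best possible for finding such a subgraph $B$ by any method.
Closing the gap between $4k-2$ and $2k$ requires a different treatment of the
vertices of small degree.

\end{document}
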